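\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}

\title[Superrigidity of surface group extensions]{Measure equivalence superrigidity of surface group extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

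\begin{document}

\begin{abstract}
We prove that the $\pi_1S$--extension of a lattice Veech group is measure equivalence superrigid: every countable group measure equivalent to it is weakly commensurable to it. The same holds for the extension of every parabolically geometrically finite subgroup of $\Mod(S)$ that is neither convex cocompact nor virtually abelian, and more generally of every subgroup with isolated cusps that contains a multitwist. In particular, there are closed surface bundles over surfaces whose fundamental groups are measure equivalence superrigid. All free ergodic probability measure preserving actions of these $4$--manifold groups are virtually $W^*$--superrigid.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ is a closed, connected, oriented surface of genus at least $2$. Each subgroup $G$ of the mapping class group $\Mod(S)$ determines an extension
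\[ 1\to \pi_1S\to \Gamma_G\to G\to 1, \]
the fundamental group of an $S$--bundle with monodromy $G$. We are concerned with how much of the bundle can be recovered from weak invariants of $\Gamma_G$.

So far this has mostly been studied through coarse geometry. By Farb--Mosher \cite{FM02a} and Hamenst\"adt \cite{Ham05}, $\Gamma_G$ is hyperbolic exactly when $G$ is convex cocompact, and Farb and Mosher \cite{FM02b} proved quasi-isometric rigidity when $G$ is a Schottky group. Mosher \cite{Mos06} asked for a theory of geometric finiteness that would admit parabolic elements. Dowdall, Durham, Leininger, and Sisto \cite{DDLS21} treated the model case. They showed that extensions of lattice Veech groups are hierarchically hyperbolic and quasi-isometrically rigid, and they introduced the wider class of \emph{parabolically geometrically finite} groups. Hierarchical hyperbolicity has since been proved for all finitely generated Veech groups \cite{Bon24} and for parabolically geometrically finite groups with cyclic peripherals \cite{DDLRS26}.

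Here we show that parabolic elements make $\Gamma_G$ rigid in a setting where there is no metric to preserve. A \emph{coupling} of countable groups $\Gamma_1,\Gamma_2$ is a nonzero standard $\sigma$--finite measure space with a measure preserving action of $\Gamma_1\times\Gamma_2$, in which each factor has a fundamental domain of finite measure. Following Gromov \cite{Gro93}, the groups are \emph{measure equivalent} if a coupling exists. Two lattices in one locally compact group are the basic example. Groups are \emph{weakly commensurable} if their quotients by suitable finite normal subgroups have isomorphic finite index subgroups. A group is \emph{measure equivalence superrigid} if every countable group measure equivalent to it is weakly commensurable to it.

\begin{theorem}\label{T:simple}
Let $G<\Mod(S)$ be a lattice Veech group or, more generally, a parabolically geometrically finite group that is neither convex cocompact nor virtually abelian. Then $\Gamma_G$ is measure equivalence superrigid.
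\end{theorem}

For a lattice Veech group, both $\pi_1S$ and $G$ are measure equivalent to every lattice in $\mathrm{PSL}_2(\mathbb R)$. All of the rigidity thus comes from the monodromy. We now state the general result, its consequences for group actions, and its relation to earlier work.

\subsection{Isolated cusps}
The proof needs much less than geometric finiteness, and does not even require $G$ to be finitely generated. Multitwists are always assumed to be nontrivial.

\begin{definition}\label{D:cusps}
An infinite subgroup $G<\Mod(S)$ has \emph{isolated cusps} if it acts on a set $\CP$, without a global fixed point, so that
\begin{enumerate}
\item the stabilizers of any two distinct points have finite intersection, and
\item if the stabilizer in $G$ of an essential simple closed curve is infinite, then it fixes a point of $\CP$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{T:main}
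If $G<\Mod(S)$ has isolated cusps and contains a multitwist, then $\Gamma_G$ is measure equivalence superrigid.
\end{theorem}

The theorem applies to every nonelementary subgroup of a Veech group that contains a parabolic, with $\CP$ the set of its parabolic fixed points. It also applies whenever $G$ contains a multitwist, is hyperbolic relative to infinite index subgroups, and has all its loxodromic elements pseudo-Anosov. In that case take $\CP$ to be the set of peripheral cosets. Condition (1) is almost malnormality, and (2) holds because an infinite subgroup without loxodromics is parabolic. This covers the groups in Theorem~\ref{T:simple}, as well as every irreducible, reducibly geometrically finite group \cite{ABD25} containing a multitwist.

Leininger and Reid \cite{LR06} constructed closed surface subgroups of $\Mod(S)$ containing multitwists, and these are parabolically geometrically finite \cite{Uda23}. We obtain the following.

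\begin{corollary}\label{C:bundles}
There are closed surface bundles over surfaces whose fundamental groups are measure equivalence superrigid.
\end{corollary}

We know of no earlier closed aspherical manifold of positive dimension with this property.

\subsection{Rigidity of couplings}
Theorem~\ref{T:main} rests on a description of all couplings between extension groups. For $i=1,2$, let $G_i<\Mod(S_i)$ and write $\Pi_i=\pi_1S_i$ and $\Gamma_i=\Gamma_{G_i}$. Let $\Comm(\Pi_1,\Pi_2)$ be the countable set of isomorphisms between finite index subgroups of $\Pi_1$ and $\Pi_2$, where two are identified if they agree on a finite index subgroup. The groups $\Gamma_i$ act on this set through their conjugation actions on $\Pi_i$.

We call a coupling $\Sigma$ of $\Gamma_1$ with $\Gamma_2$ \emph{geometric} if there is a Borel map $\Phi\colon\Sigma\to\Comm(\Pi_1,\Pi_2)$ satisfying
\begin{equation}\label{E:Phi}
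\Phi((\gamma_1,\gamma_2)x)=\gamma_2\circ\Phi(x)\circ\gamma_1^{-1}
\end{equation}
almost everywhere. We call $\Sigma$ \emph{fiber-preserving} if, up to a null set, it is a countable union of Borel sets $U$ with the following property: whenever $x$ and $(\gamma_1,\gamma_2)x$ lie in $U$, the image of $\gamma_1$ in $G_1$ has finite order if and only if the image of $\gamma_2$ in $G_2$ does. The first of the next two theorems makes no assumption about cusps.

\begin{theorem}\label{T:fibered}
Suppose $G_1$ contains a pseudo-Anosov and a multitwist, and let $G_2$ be arbitrary. Then every fiber-preserving coupling of $\Gamma_1$ with $\Gamma_2$ is geometric.
\end{theorem}

\begin{theorem}\label{T:couplings}
Suppose $G_1$ and $G_2$ have isolated cusps and each contains a multitwist. Then every coupling of $\Gamma_1$ with $\Gamma_2$ is geometric.
\end{theorem}

Thus the measure equivalence class determines the bundle up to finite covers.

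\begin{corollary}\label{C:classification}
For $G_1,G_2$ as in Theorem~\ref{T:couplings}, the groups $\Gamma_1$ and $\Gamma_2$ are measure equivalent if and only if some isomorphism between finite index subgroups of them carries a finite index subgroup of $\Pi_1$ onto one of $\Pi_2$. The extensions of lattice Veech groups in genus $2$ fall into infinitely many measure equivalence classes.
\end{corollary}

\subsection{Orbit equivalence and von Neumann algebras}
Two actions are \emph{stably orbit equivalent} if their orbit relations become isomorphic after restricting to sets of positive measure and rescaling. They are \emph{virtually conjugate} if, after dividing by finite normal subgroups, they are induced from conjugate actions of finite index subgroups.

\begin{corollary}\label{C:actions}
Let $G$ be as in Theorem~\ref{T:main} and let $\Lambda$ be any countable group. Let $\Gamma_G\curvearrowright X$ and $\Lambda\curvearrowright X'$ be free, ergodic, probability measure preserving actions.
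\begin{enumerate}
\item If the actions are stably orbit equivalent, they are virtually conjugate.
\item If $G$ is word hyperbolic and $L^\infty(X)\rtimes\Gamma_G\cong L^\infty(X')\rtimes\Lambda$, then the actions are virtually conjugate.
\end{enumerate}
\end{corollary}

Both parts apply to lattice Veech groups and to the Leininger--Reid surface groups.

\subsection{Earlier work and the role of parabolics}
The passage from self-couplings to superrigidity is due to Furman \cite{Fur99a}. Kida \cite{Kid10} proved that mapping class groups are measure equivalence superrigid, which includes $\Gamma_G$ for $G=\Mod(S)$. Chifan and Kida \cite{CK15} treated Torelli groups and surface braid groups. Further examples include $\mathrm{Out}(F_n)$ \cite{GH21}, handlebody groups \cite{HeH21}, and most Higman groups \cite{HoH22}.

We use Kida's structure theory for amenable subrelations, together with his idea, descended from Adams \cite{Ada94}, of detecting twists through their normalizers. For mapping class groups, the commutation of twists recovers the curve complex, and Ivanov's theorem on its automorphisms finishes the proof. For a Veech extension, commutation only recovers a disjoint union of trees of infinite valence, which has uncountably many automorphisms. The additional structure we extract is the way in which edges of different trees \emph{cross}. Crossing pairs form the dual square complex of two multicurves, an instance of Guirardel's core \cite{Gui05}. They play the part taken by strips in different directions in \cite[\S5]{DDLS21}. Our division of the problem into recognizing the fiber and then analyzing fiber-preserving maps follows Mosher's scheme for quasi-isometries \cite{Mos03,Mos06}.

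The multitwist hypothesis in Theorem~\ref{T:main} cannot simply be removed. A cyclic pseudo-Anosov group has isolated cusps, and its extension is a lattice in $\mathrm{PSL}_2(\mathbb C)$. Our methods do not address the following.

\begin{question}
Is $\Gamma_G$ measure equivalence superrigid when $G$ is convex cocompact and not virtually cyclic?
\end{question}

\subsection{Outline and proofs}
In \S\ref{S:setup} we fix notation and describe a coupling locally as one equivalence relation carrying two cocycles. In \S\ref{S:Kida} we deduce from Kida's theory that an amenable subrelation normalized by a nonamenable part of the fiber must centralize a subsurface group.

In \S\ref{S:fiber} we recognize the fiber. A multitwist in $G_1$ gives a graph manifold subgroup of $\Gamma_1$, and each of its vertex groups is sent into the stabilizer of a cusp of $G_2$. Adjacent vertex groups select the same cusp. The fiber lies in every conjugate of the graph manifold group, so it fixes two cusps and has trivial image in $G_2$.

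In \S\ref{S:fibered} we prove Theorem~\ref{T:fibered}. We first show that the vertex groups are matched with the pieces of a multicurve on $S_2$. This gives a measurable family of tree isomorphisms, which preserve crossing by Poincar\'e recurrence. For two filling multicurves, such an isomorphism is determined by finitely many values, so the family is piecewise constant. The remaining results are derived in \S\ref{S:rigidity}.

\section{Setup: Groups, trees, and couplings}\label{S:setup}

\subsection{The extension group}
Fix $p\in S$, and put $\dot S=S\smallsetminus\{p\}$ and $\Pi=\pi_1(S,p)$. By the Birman exact sequence, $\Gamma=\Gamma_G$ is the preimage of $G$ in $\Mod(\dot S)$. We write $\bar\gamma\in G$ for the image of $\gamma\in\Gamma$. Finite index subgroups of $\Pi$ have trivial centralizer in $\Mod(\dot S)$ and in the countable group $\Comm(\Pi)=\Comm(\Pi,\Pi)$. Hence $\Gamma$ embeds in $\Comm(\Pi)$, and
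\begin{equation}\label{E:icc}
\text{every nontrivial element of $\Comm(\Pi)$ has infinitely many $\Pi$--conjugates.}
\end{equation}

We say $G$ is \emph{pure} if it acts trivially on $H_1(S;\mathbb Z/3)$. Then $\Gamma$ acts trivially on $H_1(\dot S;\mathbb Z/3)$, and we may use the following facts from \cite{Iva92} on both surfaces. The group is torsion free. An element preserving a multicurve preserves each of its curves and complementary components, and its restriction to a component is trivial or of infinite order. On each component of the complement of its canonical reduction system, an element is the identity or pseudo-Anosov.

\begin{lemma}\label{L:cusps}
If $G$ has isolated cusps, then it has no finite orbit in $\CP$, its finite index subgroups have isolated cusps, and it contains a pseudo-Anosov.
\end{lemma}

\begin{proof}
A finite orbit is fixed pointwise by an infinite subgroup, so it is a single point, which is excluded. The second claim follows. If $G$ contained no pseudo-Anosov, then by \cite{Iva92} a finite index subgroup would fix a curve, and hence a point of $\CP$.
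\end{proof}

\subsection{Pieces and their centralizers}
Write $S=\HH/\Pi$ and represent curves by geodesics. A \emph{piece} of a nonempty multicurve $\alpha$ is a component $R$ of the complement in $\HH$ of the preimage of $\alpha$. Its stabilizer $\Pi_R<\Pi$ is a \emph{piece group}. This is a finitely generated nonabelian free group, and $R$ is the interior of the convex hull of its limit set. In particular, commensurable piece groups are equal.

The pieces of $\alpha$ are the vertices of the dual tree $T_\alpha$, whose edges are the lifts of the curves of $\alpha$. The group $\Pi$ acts faithfully and minimally on $T_\alpha$. For distinct vertices $v,w$, the intersection $\Pi_v\cap\Pi_w$ is the maximal cyclic subgroup $\Pi_e$ if $v,w$ span an edge $e$, and is trivial otherwise.

For a nonabelian subgroup $K<\Pi$, let $Z(K)$ be its centralizer in $\Gamma$. Since $Z(K)\cap\Pi=1$, this group maps isomorphically to a subgroup $\bar Z(K)<G$. The image depends only on the $\Pi$--conjugacy class of $K$.

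\begin{lemma}\label{L:centralizers}
Let $G$ be pure and let $K<\Pi$ be nonabelian.
\begin{enumerate}
\item If $1\ne z\in Z(K)$, then there is a piece $A$ of the canonical reduction system of $\bar z$ with $K<\Pi_A$ and $z\in Z(\Pi_A)$.
\item If $g\in G$ and $g^k\in\bar Z(K)$ for some $k\geq1$, then $g\in\bar Z(K)$.
\item If $R,R'$ are intersecting pieces, of possibly different multicurves, then $\bar Z(\Pi_R)\cap\bar Z(\Pi_{R'})=\bar Z(\langle\Pi_R,\Pi_{R'}\rangle)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\sigma$ be the canonical reduction system of $\bar z$. By Nielsen--Thurston theory, a closed geodesic whose class is fixed by $\bar z$ either covers a curve of $\sigma$ or lies in a component on which $\bar z$ is the identity. So $\sigma$ is nonempty and every element of $K$ is elliptic on $T_\sigma$. Every finitely generated subgroup of $K$ therefore fixes a vertex, which is unique if the subgroup is nonabelian. Hence $K<\Pi_A$ for a piece $A$. As $K$ contains a nonperipheral element of $\Pi_A$, the class $\bar z$ is the identity on the image of $A$, and has a lift $z'\in Z(\Pi_A)$. Finally $z^{-1}z'\in Z(K)\cap\Pi=1$.

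(2) The classes $g$ and $g^k$ have the same canonical reduction system and the same identity components. Now apply (1).

(3) Let $g\neq1$ have lifts $z\in Z(\Pi_R)$ and $z'\in Z(\Pi_{R'})$. The pieces $A,A'$ provided by (1) contain $R,R'$ respectively. They are intersecting pieces of one multicurve, so they are equal, and $z$ centralizes both groups. The reverse inclusion is clear.
\end{proof}

Let $\tau\in G$ be a multitwist with support $\alpha$. For each vertex $v$ of $T_\alpha$, let $z_v\in Z(\Pi_v)$ be the lift of $\tau$, and define the \emph{vertex group}
\[ \Upsilon_v=\Pi_v\times\langle z_v\rangle. \]
If $v,w$ span an edge $e$, then $z_v^{-1}z_w\in\Pi$ centralizes $\Pi_e$ and so belongs to it. Thus the \emph{edge group} $\Upsilon_e=\Pi_e\times\langle z_v\rangle=\Pi_e\times\langle z_w\rangle$ lies in $\Upsilon_v\cap\Upsilon_w$.

\subsection{Crossing}
Edges $e$ of $T_\alpha$ and $f$ of $T_\beta$ \emph{cross} if the corresponding geodesics do. Equivalently, $\Pi_f$ is loxodromic on $T_\alpha$ and $e$ lies on its axis. We say $\alpha,\beta$ \emph{fill} if every closed geodesic in $S$ crosses one of them.

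Given multicurves $\alpha',\beta'$ on a second surface, a \emph{matching} is a pair of isomorphisms $T_\alpha\to T_{\alpha'}$ and $T_\beta\to T_{\beta'}$, both denoted $\theta$, such that $e$ crosses $f$ if and only if $\theta(e)$ crosses $\theta(f)$.

\begin{lemma}\label{L:matching}
Suppose $\alpha,\beta$ fill. Two matchings with the same target that agree on the endpoints of one crossing pair of edges are equal.
\end{lemma}

\begin{proof}
It suffices to consider a matching of $(T_\alpha,T_\beta)$ with itself that fixes the endpoints of crossing edges $e,f$. Let $w$ be an endpoint of $f$. The geodesic $e$ meets the piece $w$ in a bounded segment, so exactly one edge $f'\ne f$ at $w$ crosses $e$. The matching must fix $f'$ and its endpoints. The same holds with the two trees exchanged. Thus the hypothesis passes from each intersection point of the lifted multicurves to the four neighboring ones. The union of the lifts is connected, so the matching is the identity.
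\end{proof}

\subsection{Couplings and equivalence relations}\label{S:relations}
Let $\Sigma$ be a coupling of $\Gamma_1$ with $\Gamma_2$, as in the introduction. Null sets are ignored from now on. Let $\Gamma_i^0\lhd\Gamma_i$ be the finite index subgroup acting trivially on $H_1(S_i;\mathbb Z/3)$. Let $W$ be a probability space with a free measure preserving action of $\Gamma_1\times\Gamma_2$, such as a Bernoulli shift.

\begin{lemma}\label{L:reduction}
If $\Sigma\times W$ is geometric as a coupling of $\Gamma_1^0$ with $\Gamma_2^0$, then $\Sigma$ is geometric as a coupling of $\Gamma_1$ with $\Gamma_2$.
\end{lemma}

\begin{proof}
First, a coupling of extension groups admits at most one map satisfying \eqref{E:Phi}. Indeed, given two such maps, $\Phi^{-1}\Phi'$ descends to the quotient by the second group. It pushes the finite measure there to a measure on $\Comm(\Pi_1)$ invariant under conjugation by $\Pi_1$. By \eqref{E:icc}, that measure is concentrated at the identity.

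Now let $\Phi$ be the given map on $\Sigma\times W$. Its two pullbacks to $\Sigma\times W\times W$ agree, so it descends to $\Sigma$. For $\gamma_i\in\Gamma_i$, the map $x\mapsto\gamma_2^{-1}\Phi((\gamma_1,\gamma_2)x)\gamma_1$ is again equivariant under $\Gamma_1^0\times\Gamma_2^0$, and so equals $\Phi$.
\end{proof}

The hypotheses of Theorems~\ref{T:fibered} and~\ref{T:couplings} survive this replacement. \emph{Until the end of \S\ref{S:fibered} we therefore assume that $G_1,G_2$ are pure and that $\Gamma_1\times\Gamma_2$ acts freely on $\Sigma$.} Then $\Gamma_1$ acts freely on the finite measure space $X_1=\Sigma/\Gamma_2$, and $\Gamma_2$ acts freely on $X_2=\Sigma/\Gamma_1$.

Call a Borel set $Y\subset\Sigma$ of positive measure \emph{small} if it lies in a fundamental domain for each $\Gamma_i$. Countably many small sets cover $\Sigma$. Fix one, and view it inside both $X_1$ and $X_2$. The two orbit relations restrict to the same equivalence relation $\CR$ on $Y$. There are cocycles $\rho_i\colon\CR\to\Gamma_i$, defined by
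\[ y=(\rho_1(y,x),\rho_2(y,x))\,x, \]
and we write $\bar\rho_i$ for their projections to $G_i$. For $K<\Gamma_i$, set
\[ \CR_i(K)=\rho_i^{-1}(K),\qquad \CN_i=\CR_i(\Pi_i). \]
A \emph{subset} of $Y$ will mean a Borel subset of positive measure. A statement about subrelations holds \emph{on} a subset $U$ if it holds for their restrictions to $U$. In this language, $\Sigma$ is fiber-preserving exactly when it is covered by countably many small sets on which $\CN_1=\CN_2$.

A relation is \emph{aperiodic} if its classes are infinite, and \emph{nowhere amenable} if it is amenable on no subset. For $\CA\subset\CH$, we write $\CA\lhd\CH$ if $\CH$ is a countable union of graphs of partial isomorphisms, each carrying $\CA$ on its domain onto $\CA$ on its range. This passes to subsets, and holds whenever $\CA$ is the kernel of a cocycle from $\CH$ to a countable group. See \cite{KM04,Kid10} for background.

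\begin{lemma}\label{L:basic}
Let $K,L<\Gamma_i$.
\begin{enumerate}
\item An aperiodic relation preserving a finite measure is aperiodic on every subset. In particular, if $K$ is infinite, $\CR_i(K)$ is aperiodic on every subset.
\item A relation that has a cocycle with trivial kernel into an amenable group is amenable. If $K$ is nonamenable, $\CR_i(K)$ is nowhere amenable.
\item If $\CR_i(K)\subset\CR_i(L)$ on some subset, then $K\cap L$ has finite index in $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Poincar\'e recurrence and (2) is standard. For (3), let $U$ be the subset. The translates of $(K\cap L)U\subset X_i$ by representatives of $K/(K\cap L)$ are disjoint and have equal positive measure. So there are finitely many.
\end{proof}

The following convention saves repeated partitioning of $Y$. Consider a property of subsets that is inherited by smaller subsets, such as ``$\CR_1(K)=\CR_2(L)$ on $U$''. Choose countably many subsets with the property whose union has maximal measure, and say that the property holds \emph{near $x$} if $x$ lies in this union. Only countably many properties will occur. After discarding a null set, any finitely many properties that hold near $x$ thus hold simultaneously on some subset. Moreover, if $y=(\gamma_1,\gamma_2)x\in Y$, a statement about $\CR_1(K)$ and $\CR_2(L)$ near $x$ transports to the same statement about $\CR_1(\gamma_1K\gamma_1^{-1})$ and $\CR_2(\gamma_2L\gamma_2^{-1})$ near $y$.

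\section{Normalizers of amenable subrelations}\label{S:Kida}

In this section we fix $i\in\{1,2\}$ and drop it from the notation. For a connected subsurface $Q\subset\dot S$, let $\partial_2\mathcal C(Q)$ be the space of sets of one or two points in the boundary of its curve graph. The following is Kida's classification of amenable subrelations, proved in \cite{Kid08} and summarized in \cite[\S3]{Kid10}.

\begin{theorem}[Kida]\label{T:Kida}
Let $\CA\lhd\CH\subset\CR$ on a subset $U$, with $\CA$ amenable and aperiodic. Then $U$ is a countable union of subsets, on each of which $\rho(\CH)$ fixes a possibly empty multicurve $\sigma\subset\dot S$ such that every component $Q$ of $\dot S\smallsetminus\sigma$ satisfies one of the following.
\begin{itemize}
\item[(T)] The image of $\rho(\CA)$ in $\Mod(Q)$ is trivial.
\item[(IA)] There is an $\CH$--equivariant Borel map from the subset to $\partial_2\mathcal C(Q)$.
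\end{itemize}
In case \textup{(IA)}, every subrelation of $\CH$ on which the cocycle to $\Mod(Q)$ has trivial kernel is amenable.
\end{theorem}

Here $\sigma$ is the canonical reduction system of $\CA$, and the map in (IA) is the maximal $\CA$--equivariant one. Both are invariant under $\CH$ by normality. Kida's third type of component does not occur for amenable $\CA$. The last sentence comes from amenability of the action of $\Mod(Q)$ on $\partial_2\mathcal C(Q)$.

\begin{proposition}\label{P:normalizer}
Let $\CA\lhd\CH\subset\CR$ on a subset $U$, with $\CA$ amenable and aperiodic and $\CH$ nowhere amenable. The following hold near almost every point of $U$.
\begin{enumerate}
\item The set $\bar\rho(\CH)$ fixes an essential simple closed curve in $S$.
\item If $\CH\cap\CN$ is nowhere amenable on $U$, there is a piece group $K$ with
\[ \rho(\CH\cap\CN)\subset K\quad\text{and}\quad\rho(\CA)\subset Z(K). \]
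In particular, $\CA\cap\CN$ is trivial near that point.
\end{enumerate}
\end{proposition}

\begin{proof}
Work on one of the subsets given by Theorem~\ref{T:Kida}. If $\sigma$ were empty, (T) would contradict aperiodicity of $\CA$, and (IA) would make $\CH$ amenable. So $\sigma\neq\emptyset$. Its curves remain essential in $S$, which proves (1).

For (2), let $Q$ be the component containing the puncture, let $L<\Gamma$ be the stabilizer of $\sigma$, and put $K=L\cap\Pi$. By \cite{KLS09}, $K=\pi_1(Q\cup\{p\},p)$. This group contains $\rho(\CH\cap\CN)$, so it is not cyclic. Hence $Q\cup\{p\}$ is not an annulus, $K$ is a piece group, and the point-pushing map $K\to\Mod(Q)$ is injective. Case (IA) would now make $\CH\cap\CN$ amenable. Therefore $\rho(\CA)$ lies in the kernel of $L\to\Mod(Q)$. That kernel and $K$ are normal subgroups of $L$ with trivial intersection, so they commute.
\end{proof}

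\section{Recognizing the fiber}\label{S:fiber}

Let $\tau\in G_1$ be a multitwist with support $\alpha$. For a vertex $v$ and an edge $e$ of $T_\alpha$, write
\[ \CA_v=\CR_1(\langle z_v\rangle),\qquad \CH_v=\CR_1(\Upsilon_v),\qquad \CE_e=\CR_1(\Upsilon_e). \]
Then $\CA_v\lhd\CH_v$ is amenable and aperiodic, and $\CH_v\cap\CN_1=\CR_1(\Pi_v)$ is nowhere amenable. The relation $\CE_e$ is amenable, so nothing about it alone prevents it from lying in $\CN_2$. Its position inside $\CH_v$ does.

\begin{lemma}\label{L:edge}
There is no subset on which $\CE_e\subset\CN_2$.
\end{lemma}

\begin{proof}
Suppose $U$ is such a subset, and let $v$ be an endpoint of $e$. On $U$, the relation $\CB=\CH_v\cap\CN_2$ contains both $\CA_v$ and $\CR_1(\Pi_e)$.

If $\CB$ is nowhere amenable on $U$, apply Proposition~\ref{P:normalizer}(2) to $\CA_v\lhd\CH_v$ and $\rho_2$. It shows that $\CA_v=\CA_v\cap\CN_2$ is trivial on a subset of $U$, contradicting aperiodicity.

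So we may shrink $U$ to make $\CB$ amenable. It is aperiodic, and it is normal in $\CH_v$ as the kernel of $\bar\rho_2$. Now apply Proposition~\ref{P:normalizer}(2) to $\CB\lhd\CH_v$ and $\rho_1$. We find that $\CB\cap\CN_1$ is trivial on a subset. This is absurd, since it contains $\CR_1(\Pi_e)$.
\end{proof}

\begin{proposition}\label{P:fiber}
If $G_1$ contains a multitwist and $G_2$ has isolated cusps, then $\CN_1\subset\CN_2$ near almost every point of $Y$.
\end{proposition}

\begin{proof}
Let $G_2$ act on $\CP$ as in Definition~\ref{D:cusps}. As $G_2$ is torsion free, a nontrivial element fixes at most one point. In particular, only countably many points have nontrivial stabilizer.

By Proposition~\ref{P:normalizer}(1), near almost every $x$ the set $\bar\rho_2(\CH_v)$ fixes a curve. By Lemma~\ref{L:edge}, this set is nontrivial on every subset. So there is a unique point $P_x(v)\in\CP$ fixed by $\bar\rho_2(\CH_v)$ near $x$. If $v,w$ span an edge $e$, then $\bar\rho_2(\CE_e)$ fixes both $P_x(v)$ and $P_x(w)$ near $x$, and Lemma~\ref{L:edge} gives $P_x(v)=P_x(w)$. Since $T_\alpha$ is connected, this point depends only on $x$ and $\tau$. Call it $P_x(\tau)$.

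We define $P_x(\tau')$ in the same way for every conjugate $\tau'$ of $\tau$ in $G_1$. By uniqueness, for $(y,x)\in\CR$ and $g_i=\bar\rho_i(y,x)$ we have
\begin{equation}\label{E:cusp}
P_y(g_1\tau'g_1^{-1})=g_2P_x(\tau').
\end{equation}
Suppose that on some subset $P_x(\tau')$ does not depend on $\tau'$. After shrinking, it equals a fixed $P\in\CP$. By \eqref{E:cusp}, $\bar\rho_2(\CR)$ fixes $P$ on that subset. By Lemma~\ref{L:basic}(3), a finite index subgroup of $G_2$ fixes $P$, contrary to Lemma~\ref{L:cusps}.

Thus $Y$ is covered by countably many subsets on each of which, for some $\tau'$, the points $P_x(\tau)$ and $P_x(\tau')$ are constant and distinct. On such a subset, \eqref{E:cusp} shows that $\bar\rho_2(\CN_1)$ fixes both points, and so is trivial.
\end{proof}

\section{Fiber-preserving couplings}\label{S:fibered}

In this section we prove Theorem~\ref{T:fibered}. Fix a small set $Y$ on which $\CN_1=\CN_2$, and denote this relation by $\CN$. We keep $\tau$, $\alpha$, $\CA_v$, and $\CH_v$ as in \S\ref{S:fiber}, and set
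\[ \CM=\bar\rho_1^{-1}(\langle\tau\rangle). \]
This relation contains $\CN$ and every $\CH_v$.

\subsection{Inert subgroups}
A finitely generated nonabelian subgroup $K<\Pi_2$ is \emph{inert} on a subset if $\bar\rho_2(\CM)\subset\bar Z(K)$ there. Being inert is invariant under conjugation in $\Pi_2$. The next two lemmas identify the maximal inert subgroups with the vertices of $T_\alpha$.

\begin{lemma}\label{L:forward}
Let $v$ be a vertex of $T_\alpha$. Near almost every point of $Y$, there is an inert piece group $K$ with $\CR_1(\Pi_v)\subset\CR_2(K)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:normalizer}(2), $Y$ is covered by countably many subsets $U$ on which $\CR_1(\Pi_v)\subset\CR_2(K)$ and $\bar\rho_2(\CA_v)\subset\bar Z(K)$, for some piece group $K$. We must promote the second inclusion from $\CA_v$ to $\CM$, which we do by averaging over the fiber.

Let $X=\Pi_1Y\subset X_1$. Since $\bar\rho_2$ is trivial on $\CN$, it extends uniquely to a cocycle $c$ on the $\Gamma_1$--orbit relation restricted to $X$ that is trivial on $\Pi_1$--orbits. Let $\Omega=G_2/\bar Z(K)$, with base coset $o$. For $x\in X$ whose $\langle z_v\rangle$--orbit contains a point $x_0\in U$, put $D(x)=c(x,x_0)o$. This does not depend on $x_0$. For $\omega\in\Omega$, let $m_x(\omega)$ be the conditional expectation of the indicator of $\{D=\omega\}$ with respect to the $\Pi_1$--invariant Borel sets. Then $m_x$ is a measure on $\Omega$ of mass at most $1$, and $m_x(o)>0$ for almost every $x\in U$.

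Let $z\in\langle z_v\rangle$. Since $z$ normalizes $\Pi_1$, it commutes with the conditional expectation, and $x\mapsto c(zx,x)$ is a $\Pi_1$--invariant function on $X\cap z^{-1}X$. On this set, $D(x)$ is defined exactly when $D(zx)$ is, and $D(zx)=c(zx,x)D(x)$. Hence $m_{zx}=c(zx,x)_*m_x$. As $m$ is also $\Pi_1$--invariant, we get
\[ m_y=\bar\rho_2(y,x)_*m_x\qquad\text{for }(y,x)\in\CM. \]
Cover $U$ by countably many subsets on each of which, for some $\epsilon>0$, the finite set $\{\omega\mid m_x(\omega)>\epsilon\}$ is constant and contains $o$. On such a subset, every element of $\bar\rho_2(\CM)$ permutes this finite set, so it has a positive power in $\bar Z(K)$. By Lemma~\ref{L:centralizers}(2), it lies in $\bar Z(K)$.
\end{proof}

\begin{lemma}\label{L:backward}
Suppose $K$ is inert on $U$. Near almost every point of $U$, there is a vertex $u$ of $T_\alpha$ with $\CR_2(K)\subset\CR_1(\Pi_u)$.
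\end{lemma}

\begin{proof}
On $U$, consider
\[ \CB=\CM\cap\CR_2(Z(K))\quad\text{and}\quad\CH=\CM\cap\CR_2(K\times Z(K)). \]
Then $\CB\lhd\CH$, being the kernel of a cocycle to $K$, and $\CH\cap\CN=\CR_2(K)$ is nowhere amenable. The relation $\CB\cap\CN$ is trivial, so $\bar\rho_1\colon\CB\to\langle\tau\rangle$ has trivial kernel and $\CB$ is amenable.

To see that $\CB$ is aperiodic, define a relation $\CB^+$ on $\Pi_2U\subset X_2$ as follows. Two points are related if they lie in one $Z(K)$--orbit and their $\Pi_2$--orbits contain $\CM$--equivalent points of $U$. Because $\CN\subset\CM$, this is an equivalence relation, and its restriction to $U$ is $\CB$. For any vertex $v$ and almost every $x\in U$, the $\CA_v$--class of $x$ contains infinitely many points $y\in U$, and these lie in distinct $\CN$--classes. Since $K$ is inert, each $\bar\rho_2(y,x)$ has a lift $z\in Z(K)$. The point $zx\in\Pi_2y$ is then $\CB^+$--equivalent to $x$. So the $\CB^+$--classes meeting $U$ are infinite, and $\CB$ is aperiodic by Lemma~\ref{L:basic}(1).

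We can now apply Proposition~\ref{P:normalizer}(2) to $\CB\lhd\CH$ and $\rho_1$. Near almost every point of $U$, it gives a piece group $K'<\Pi_1$ with $\CR_2(K)\subset\CR_1(K')$ and $\rho_1(\CB)\subset Z(K')$. Thus $K'$ is centralized by a lift of a nontrivial power of $\tau$. By Lemma~\ref{L:centralizers}(1), $K'<\Pi_u$ for some vertex $u$.
\end{proof}

\subsection{From vertex groups to trees}

\begin{proposition}\label{P:trees}
For almost every $x\in Y$ there are a multicurve $\alpha_x\subset S_2$ and an isomorphism $\theta_x\colon T_\alpha\to T_{\alpha_x}$, depending measurably on $x$, such that $\alpha_y=\alpha_x$ and
\begin{equation}\label{E:theta}
\theta_y\circ\rho_1(y,x)=\rho_2(y,x)\circ\theta_x\qquad\text{for }(y,x)\in\CN.
\end{equation}
\end{proposition}

\begin{proof}
Fix $x$ outside a suitable null set. For each vertex $v$, Lemmas~\ref{L:forward} and~\ref{L:backward} give a piece group $K_v$, inert near $x$, and a vertex $u$ with
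\[ \CR_1(\Pi_v)\subset\CR_2(K_v)\subset\CR_1(\Pi_u)\quad\text{near }x. \]
Lemma~\ref{L:basic}(3) forces $u=v$, so
\begin{equation}\label{E:vertex}
\CR_1(\Pi_v)=\CR_2(K_v)\quad\text{near }x.
\end{equation}
By the same lemma, this determines the commensurability class of the piece group $K_v$, and hence $K_v$ itself. Let $R_v\subset\HH$ be the corresponding piece. We record two facts.
\begin{enumerate}
\item[(a)] The group $K_v\cap K_w$ is nonabelian only if $v=w$, and it is nontrivial if $v,w$ are adjacent. Indeed, $\CR_2(K_v\cap K_w)=\CR_1(\Pi_v\cap\Pi_w)$ near $x$, and Lemma~\ref{L:basic} applies.
\item[(b)] Every subgroup that is inert near $x$ is virtually contained in some $K_u$. This follows from Lemma~\ref{L:backward}, equation \eqref{E:vertex}, and Lemma~\ref{L:basic}(3).
\end{enumerate}

The family $\{R_v\}$ is $\Pi_2$--invariant. To see this, let $n\in\Pi_2$. By (b), $nK_vn^{-1}$ is virtually contained in some $K_u$, and $n^{-1}K_un$ is virtually contained in some $K_w$. By (a), $w=v$. So $nK_vn^{-1}$ and $K_u$ are commensurable, and $nR_v=R_u$.

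The pieces $R_v$ are also pairwise disjoint. If $R_v$ meets $R_w$, then $\langle K_v,K_w\rangle$ is inert near $x$ by Lemma~\ref{L:centralizers}(3). By (b) it is virtually contained in some $K_u$, and then $v=u=w$ by (a).

It follows that the $R_v$ project to finitely many disjoint open subsurfaces of $S_2$ with geodesic boundary. Their boundary curves form a multicurve $\alpha_x$, and each $R_v$ is a piece of $\alpha_x$. The map $\theta_x(v)=R_v$ is injective, and by (a) it preserves adjacency. Its image spans a $\Pi_2$--invariant subtree of $T_{\alpha_x}$, which by minimality is the whole tree. Hence $\theta_x$ is an isomorphism. Measurability and \eqref{E:theta} follow from the characterization \eqref{E:vertex}.
\end{proof}

\subsection{From trees to commensurations}
Since $G_1$ contains a pseudo-Anosov, $\tau$ has a conjugate whose support $\beta$ fills with $\alpha$. Proposition~\ref{P:trees}, applied to that conjugate, gives multicurves $\beta_x$ and isomorphisms $T_\beta\to T_{\beta_x}$. We denote these by $\theta_x$ as well.

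\begin{lemma}\label{L:crossing}
For almost every $x$, the pair $\theta_x$ is a matching.
\end{lemma}

\begin{proof}
Let $e\subset T_\alpha$ cross $f\subset T_\beta$, and let $c$ generate $\Pi_f$, so that $e$ lies on the axis of $c$. Let $U$ be a subset on which $\alpha_x$, $\beta_x$, $e'=\theta_x(e)$, and $f'=\theta_x(f)$ are constant. By recurrence, for almost every $x\in U$ there are integers $k_+>0>k_-$ such that the points $c^{k_\pm}x\in X_1$ lie in $U$. Put $n_\pm=\rho_2(c^{k_\pm}x,x)^{-1}\in\Pi_2$. Equation \eqref{E:theta} gives
\[ n_\pm\in\Pi_{f'}\quad\text{and}\quad\theta_x(c^{-k_\pm}e)=n_\pm e'. \]
Since $e$ lies strictly between $c^{-k_+}e$ and $c^{-k_-}e$, the edge $e'$ lies strictly between $n_+e'$ and $n_-e'$.

Let $A\subset T_{\alpha_x}$ be the axis or the fixed subtree of a generator of $\Pi_{f'}$. The midpoints of our three edges are equidistant from $A$. In a tree, three distinct points on a geodesic can be equidistant from a subtree only if they lie in it. So $e'\subset A$. Since $n_+e'\ne e'$, the set $A$ is an axis, and $e'$ crosses $f'$.

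The converse is the same argument for $\theta_x^{-1}$, using recurrence in $X_2$ on subsets where $\alpha_x,\beta_x$ and the preimages of the two given edges are constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:fibered}]
Fix one crossing pair of edges. Cover $Y$ by countably many subsets $U$ on which $\alpha_x$, $\beta_x$, and the $\theta_x$--images of the four endpoints are constant. By Lemmas~\ref{L:matching} and~\ref{L:crossing}, $\theta_x$ equals a single matching $\theta$ on $U$.

Regard $\Pi_1$ and $\Pi_2$ as groups of automorphisms of $T_\alpha$ and $T_{\alpha_x}$. By \eqref{E:theta}, we have $\rho_2=\theta\rho_1\theta^{-1}$ on $\CN|_U$. By Lemma~\ref{L:basic}(3), conjugation by $\theta$ is therefore an isomorphism
\[ \varphi\colon\Pi_1\cap\theta^{-1}\Pi_2\theta\to\Pi_2\cap\theta\Pi_1\theta^{-1} \]
between finite index subgroups of $\Pi_1$ and $\Pi_2$. It satisfies $\rho_2=\varphi\circ\rho_1$ on $\CN|_U$.

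Next suppose that $\psi=(\gamma_1,\gamma_2)$ maps a subset $V\subset U$ into $U$. For $(y,x)\in\CN|_V$, the pair $(\psi y,\psi x)$ lies in $\CN|_U$, and $\rho_i(\psi y,\psi x)=\gamma_i\rho_i(y,x)\gamma_i^{-1}$. Therefore
\[ \varphi(\gamma_1n\gamma_1^{-1})=\gamma_2\varphi(n)\gamma_2^{-1} \]
for all essential values $n$ of $\rho_1$ on $\CN|_V$. By Lemma~\ref{L:basic}(3), these generate a finite index subgroup of $\Pi_1$. So $\gamma_2\varphi\gamma_1^{-1}=\varphi$ in $\Comm(\Pi_1,\Pi_2)$.

Consequently, the formula $\Phi((\gamma_1,\gamma_2)x)=\gamma_2\varphi\gamma_1^{-1}$, for $x\in U$, gives a well-defined map on $(\Gamma_1\times\Gamma_2)U$ satisfying \eqref{E:Phi}. As $Y$ and $U$ vary, countably many such invariant sets cover $\Sigma$. Making them disjoint defines $\Phi$ on all of $\Sigma$. Lemma~\ref{L:reduction} removes the standing assumptions of \S\ref{S:relations}.
\end{proof}

\section{Superrigidity}\label{S:rigidity}

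\subsection{Couplings of extension groups}

\begin{proof}[Proof of Theorem~\ref{T:couplings}]
By Lemmas~\ref{L:cusps} and~\ref{L:reduction}, we may assume that the $G_i$ are pure and that the action on $\Sigma$ is free. Proposition~\ref{P:fiber}, applied in both directions, shows that $\Sigma$ is fiber-preserving. By Lemma~\ref{L:cusps}, $G_1$ contains a pseudo-Anosov, so Theorem~\ref{T:fibered} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:classification}]
Commensurable groups are measure equivalent. Conversely, take a coupling, which we may assume is free, and a small set on which $\Phi$ has a constant value $\varphi$. There $\rho_2=\varphi\rho_1\varphi^{-1}$. By Lemma~\ref{L:basic}(3), the groups $\Gamma_1\cap\varphi^{-1}\Gamma_2\varphi$ and $\Gamma_2\cap\varphi\Gamma_1\varphi^{-1}$ have finite index in $\Gamma_1$ and $\Gamma_2$. Conjugation by $\varphi$ is the required isomorphism.

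Such an isomorphism preserves growth rates of conjugacy classes in the fiber. For Veech groups, it follows that $G_1$ and $G_2$ contain pseudo-Anosovs with the same stretch factor $\lambda$. For a translation surface, $\lambda+\lambda^{-1}$ generates the trace field \cite{KS00}. Every real quadratic field is the trace field of a lattice Veech group in genus $2$ \cite{Cal04,McM03}, which gives the last claim.
\end{proof}

\subsection{Couplings with arbitrary groups}
We use Furman's method \cite{Fur99a} in the following form; see \cite[Theorem~3.5]{Kid11} or \cite[Theorem~2.6]{BFS13}.

\begin{theorem}\label{T:Furman}
Let $\Gamma$ be a subgroup of a countable group $C$ in which every nontrivial element has infinitely many $\Gamma$--conjugates. Suppose that every coupling of $\Gamma$ with itself admits a Borel map to $C$ satisfying \eqref{E:Phi}. Then for every coupling $\Sigma$ of $\Gamma$ with a countable group $\Lambda$, there are a homomorphism $\iota\colon\Lambda\to C$ and a Borel map $\Phi\colon\Sigma\to C$ with $\Phi((\gamma,\lambda)x)=\iota(\lambda)\Phi(x)\gamma^{-1}$ almost everywhere.
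\end{theorem}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:simple}]
Let $G$ be as in Theorem~\ref{T:main}, and let $\Sigma$ be a coupling of $\Gamma=\Gamma_G$ with $\Lambda$. By \eqref{E:icc} and Theorem~\ref{T:couplings}, we may apply Theorem~\ref{T:Furman} with $C=\Comm(\Pi)$. After translating $\Phi$ and conjugating $\iota$, the set $\Sigma_0=\Phi^{-1}(1)$ has measure $m>0$. Put
\[ F=\ker\iota,\qquad\Gamma_0=\Gamma\cap\iota(\Lambda),\qquad\Lambda_0=\iota^{-1}(\Gamma_0). \]
The set $(\Gamma\times\Lambda)\Sigma_0$ is the disjoint union of the sets $\Phi^{-1}(b)$ with $b\in\iota(\Lambda)\Gamma$, each of measure $m$.

A fundamental domain for $\Gamma$ in this union has measure $[\Lambda:\Lambda_0]\,m$. So $m$ and $[\Lambda:\Lambda_0]$ are finite. The group $F$ preserves $\Sigma_0$ and has a fundamental domain there, so $F$ is finite. A fundamental domain for $\Lambda$ in the union has measure $[\Gamma:\Gamma_0]\,m/|F|$, so $[\Gamma:\Gamma_0]$ is finite too. Since $\Lambda_0/F\cong\Gamma_0$, this proves Theorem~\ref{T:main}.

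Now let $G$ be parabolically geometrically finite. By definition \cite{DDLS21}, $G$ is hyperbolic relative to subgroups that are virtually abelian groups of multitwists, and its coned-off Cayley graph embeds equivariantly and quasi-isometrically in the curve graph. So its loxodromics are pseudo-Anosov. If $G$ is not convex cocompact, some peripheral subgroup is infinite and contains a multitwist. If $G$ is not virtually abelian, the peripheral subgroups have infinite index. As explained after Theorem~\ref{T:main}, that theorem then applies, as it does to lattice Veech groups. This proves Theorem~\ref{T:simple}, and Corollary~\ref{C:bundles} with it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:actions}]
(1) A stable orbit equivalence gives an ergodic coupling $\Sigma$ of $\Gamma=\Gamma_G$ with $\Lambda$ such that $\Sigma/\Lambda\cong X$ and $\Sigma/\Gamma\cong X'$, equivariantly and up to scaling \cite[\S3]{Fur99b}. In the notation above, ergodicity gives $\Sigma=(\Gamma\times\Lambda)\Sigma_0$. The stabilizer of $\Sigma_0$ is $\{(\iota(\lambda),\lambda)\mid\lambda\in\Lambda_0\}$. Hence $X'$ is induced from the resulting action of $\Lambda_0$ on $\Sigma_0$, and $X$ is induced from the action of $\Gamma_0\cong\Lambda_0/F$ on $\Sigma_0/F$. This is virtual conjugacy.

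(2) The group $G$ contains a pseudo-Anosov and a multitwist, so it is nonelementary. Chifan, Ioana, and Kida \cite{CIK15}, building on Popa--Vaes \cite{PV14}, proved the following for any extension $\Gamma$ of one nonelementary hyperbolic group by another. For every free, ergodic, probability measure preserving action, $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy. We may thus assume that the given isomorphism carries $L^\infty(X)$ to $L^\infty(X')$. By Singer's theorem \cite{Sin55} the actions are orbit equivalent, and (1) applies.
\end{proof}

\end{document}
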